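\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\var}{Var}

\title{KPZ Exponents and Diffusive Increments for a Lattice Path with I.I.D.\ Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the solid-on-solid directed polymer on $\ZZ^2$ in an i.i.d.\ environment with an arbitrary bounded, nonconstant law. It is a single level line of a dimer height function, with random weights in place of periodic ones. We prove that the free energy has diffusive increments, and that its limit is a strictly convex, continuously differentiable function of the tilt. At every tilt we determine, up to constants and in terms of this limit, the variance of the free energy and the displacement of the endpoint. Both are $O(n^{2/3})$ at almost every tilt. Both have order exactly $n^{2/3}$ wherever the limit has a finite nonzero second derivative, as predicted by Huse and Henley and by Kardar, Parisi and Zhang. The proof uses neither exact solvability nor an explicit stationary measure.
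\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and informal description of results}

A dimer cover of a planar bipartite graph can be drawn as a family of nonintersecting paths, the level lines of its height function. For doubly periodic edge weights, the large scale behavior of these paths is encoded by a \emph{spectral curve} \cite{KOS06,BB23}. Berggren and Nicoletti \cite{BN25} used this curve to describe the height fluctuations of the periodic Aztec diamond by a Gaussian free field and a discrete Gaussian vector, and they argued that such laws should be universal. These objects have since been found in further geometries \cite{Nic25,CD26,BGG26,Hua26}.

After periodic weights, the natural spatially homogeneous choice is independent and identically distributed weights. There is then no spectral curve, and different universal laws are expected \cite{ZMS96}. Exact structure is known to survive only for special distributions, such as the Gamma weights of \cite{DVP25}. The difficulty is already present for one level line, which is a \emph{directed polymer}. With periodic weights, a path of length $n$ wanders a distance $n^{1/2}$, and its free energy is linear in $n$ up to a bounded error. With i.i.d.\ weights, it is predicted \cite{HH85,KPZ86} to wander a distance $n^{2/3}$, with free energy fluctuations of order $n^{1/3}$, regardless of the weight distribution. This prediction is the subject of the present paper.

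The two exponents have been established for exactly solvable models \cite{BDJ99,Joh00,CG06,BCS06,BQS11,Sep12}, and for other growth models whose stationary measures are explicit products \cite{BKoS12,LNS23}. For general weights of fixed strength, the results known to us are far weaker. The variance is $O(n/\log n)$ \cite{BKS03,AZ13}, and a small power saving was announced for rotationally invariant first passage percolation in \cite{BSS23}. Lower bounds on the variance are logarithmic, or $n^{1/4}$ under a curvature hypothesis \cite{WA90,NP95,Piz97}. In continuum models with a shear symmetry, the wandering exponent lies in $[3/5,3/4]$; see \cite{DEHP24} and its references. One relation between the two exponents is known conditionally \cite{Cha13,AD13}.

The missing second relation says that the free energy, as a function of the starting point, has increments of the same size as those of a random walk. In the solvable models this is read off from the stationary measure. For general weights, stationary measures exist \cite{JR20} but are not explicit. Cator and Pimentel \cite{CP12} identified their diffusivity as a route to the exponent $1/3$.

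We prove this diffusivity for the polymer with two-sided geometric steps and any bounded, nonconstant i.i.d.\ weights. From it we deduce that \textbf{the variance of the free energy and the displacement of the endpoint have the order which KPZ scaling theory assigns to them in terms of the limit shape}. We also deduce that the limit shape is strictly convex and differentiable. For periodic weights the corresponding curve is an arc of the outer oval of the spectral curve, and its regularity comes from algebraic geometry. For random weights, differentiability of the shape function was known in continuous space \cite{BD23}.

\subsection{Statement of results}

Fix $J>0$. Let $\omega(x,k)$, $x\in\ZZ$, $k\ge1$, be i.i.d.\ nonconstant random variables with $|\omega|\le B$. No smallness is assumed, so the inverse temperature is absorbed into $J$ and $\omega$. For a \emph{tilt} $\theta\in(-J,J)$, let
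\begin{equation}\label{eq:model}
p_\theta(x)=\frac{e^{-J|x|+\theta x}}{1-e^{-2J}},\qquad
Z_n^\theta(x)=\sum_{\substack{\gamma_1,\dots,\gamma_n\in\ZZ\\ \gamma_0=x}}\ \prod_{k=1}^n p_\theta(\gamma_k-\gamma_{k-1})\,e^{\omega(\gamma_k,k)} .
\end{equation}
The \emph{free energy} is $h_n^\theta(x)=\log Z_n^\theta(x)$. The \emph{polymer measure} $\mu_{n,x}^\theta$ gives each path a probability proportional to its term in \eqref{eq:model}. We write $\mu(X)$ for an average under a polymer measure, and $\EE$ for the average over $\omega$. We omit $x$ when it is $0$, and $\theta$ when it is clear.

Throughout, $I$ is a compact subinterval of $(-J,J)$. The positive constants $c,C,n_0$ depend only on $J$, $I$ and the law of $\omega$, and may change from line to line.

\subsubsection{Diffusivity of the increments}

Let $\Delta_n(r)=h_n(r)-h_n(0)$. By translation invariance it has mean zero.

\begin{theorem}\label{thm:incr}
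For $\theta\in I$ and all $n,r\ge1$,
\[
\EE[\Delta_n(r)^2]\le Cr,\qquad \EE[\Delta_n(r)^4]\le Cr^2 .
\]
For $r\ge2$ we also have $\liminf_{n\to\infty}\EE[\Delta_n(r)^2]\ge cr$.
\end{theorem}

\subsubsection{The limit shape and the order of the fluctuations}

The limit $\Lambda(\theta)=\lim_n \EE[h_n^\theta]/n$ exists and is convex; see Section~\ref{subsec:upper}.

\begin{theorem}\label{thm:shape}
The function $\Lambda$ is strictly convex and continuously differentiable, and $\Lambda'$ is a homeomorphism from $(-J,J)$ onto $\RR$.
\end{theorem}

We call $\Lambda'(\theta)$ the \emph{velocity}. Let $d=d_n(\theta)$ be the unique positive solution of
\begin{equation}\label{eq:dn}
n\,d^{2}\,\big(\Lambda'(\theta+d)-\Lambda'(\theta-d)\big)=1,
\end{equation}
and set $\ell_n(\theta)=d_n(\theta)^{-2}$. Our main result makes no assumption on $\Lambda$.

\begin{theorem}\label{thm:main}
For all $\theta\in I$ and $n\ge n_0$,
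\[
c\,\ell_n(\theta)\le \var[h_n^\theta]\le C\ell_n(\theta),\qquad
c\,\ell_n(\theta)\le \EE\,\mu_n^\theta\big(|\gamma_n-n\Lambda'(\theta)|\big)\le C\ell_n(\theta).
\]
Moreover, $0\le n\Lambda(\theta)-\EE[h_n^\theta]\le C\ell_n(\theta)^{1/2}$ and $c\,n^{1/2}\le\ell_n(\theta)\le Cn/\log n$.
\end{theorem}

\begin{cor}\label{cor:kpz}
Let $X_n(\theta)$ denote either $\var[h_n^\theta]$ or $\EE\,\mu_n^\theta(|\gamma_n-n\Lambda'(\theta)|)$.
\begin{enumerate}[(i)]
\item For Lebesgue almost every tilt $\theta$, $\ \limsup_n n^{-2/3}X_n(\theta)<\infty$.
\item For Lebesgue almost every velocity $\Lambda'(\theta)$, $\ \liminf_n n^{-2/3}X_n(\theta)>0$.
\item If $\theta\in I$ and $\Lambda''(\theta)$ exists in $(0,\infty)$, then for all large $n$
\[
c\,(\Lambda''(\theta)\,n)^{2/3}\le X_n(\theta)\le C\,(\Lambda''(\theta)\,n)^{2/3}.
\]
\end{enumerate}
\end{cor}

\subsubsection{Scope of the results}

The hypothesis in (iii) is the usual nondegeneracy condition of KPZ theory. We do not prove that it holds. In particular, we cannot exclude that $\Lambda'$ is a singular function, so the sets of tilts in (i) and (ii) are not shown to meet. The geometric steps are used in Lemma~\ref{lem:ratio}, which fails for nearest neighbor steps, and we make no claim for that model or at zero temperature. Finally, we treat one level line. We do not address a positive density of lines, which is the regime of the conjecture in \cite[Section 4.5]{BN25}.

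\subsection{Proof outline}

The proof has an algebraic part, which produces an exact identity, and an analytic part, which turns it into estimates.

\paragraph{The algebraic part} compares $\Delta_n(r+1)$ with $\Delta_n(r)$. Cut the system at a fixed time, and translate the future by one unit relative to the past, one site at a time from right to left. The pair $(Z_n(0),Z_n(r))$ then traces a polygon in the plane, along which we integrate a suitable one form. At time $0$ the integral is the quantity of interest, and at time $n$ it vanishes.

Moving the cut across a row of i.i.d.\ weights leaves the expected integral unchanged. The reason is that each side of the polygon is a one dimensional motion, along which every one form has a primitive. Moving the cut across a geometric step sweeps out triangles, all with the same orientation. The area of each triangle contains a $2\times2$ determinant, which is the weight of two paths meeting for the first time at a given vertex. Since two paths meet for the first time at most once, the sum over all times is bounded.

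In Gaussian environments, integration by parts combined with the antisymmetry of two copies of the polymer was used for the KPZ equation by Gu and Quastel \cite{GQ24}; see also \cite{GK23}. Our identity plays a similar role for arbitrary lattice weights, where there is neither an infinitesimal translation nor Gaussian calculus. The idea of localizing an antisymmetric pairing at the vertices where paths merge comes from the Poisson bracket of Goncharov and Kenyon \cite{GK13}.

\paragraph{The analytic part} follows the scheme of \cite{CG06,BCS06}. The variance is bounded by the displacement of the endpoint, and by convexity in $\theta$ the displacement is bounded by the fluctuations at nearby tilts. Theorem~\ref{thm:incr} replaces the explicit stationary measures of those works. For the lower bound, a path crossing inequality in the style of \cite{AW99} transfers the diffusivity of a very long polymer to one of length $n$.

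\subsection{Plan of the paper}
\begin{itemize}
\item Section~\ref{sec:bg} represents the polymer on a planar network and collects facts about two paths.
\item Section~\ref{sec:incr} states the translation identity and derives Theorem~\ref{thm:incr} from it.
\item Section~\ref{sec:fluct} proves Theorems~\ref{thm:shape} and~\ref{thm:main} and Corollary~\ref{cor:kpz}.
\item Section~\ref{sec:transl} proves the identity. It can be read directly after Section~\ref{sec:bg}.
\item Appendix~\ref{app:bks} adapts the classical $n/\log n$ bound to our model.
\end{itemize}

\section{Background}\label{sec:bg}

In this section and the next, $\theta\in I$ and $n\geq 1$ are fixed. We put
\[
a=e^{\theta-J},\qquad b=e^{-\theta-J},\qquad W_k(x)=e^{\omega(x,k)} .
\]

\subsection{Transition matrices and the planar network}

Define the geometric steps
\[
(G_+\chi)(x)=\sum_{i\ge0}a^i\chi(x+i),\qquad (G_-\chi)(x)=\sum_{i\ge0}b^i\chi(x-i).
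\]
These are the period one versions of the even transition matrices of \cite[Section 2.1]{BN25}. They commute, and summing a geometric series gives
\begin{equation}\label{eq:factor}
(G_+G_-\chi)(x)=\sum_y p_\theta(y-x)\chi(y)=\frac{(G_+\chi)(x)+b\,(G_-\chi)(x-1)}{1-ab}.
\end{equation}

The network $\mathcal N$ consists of $2n$ horizontal \emph{lines}, each a copy of $\ZZ$, stacked from bottom to top. Step $k$ has a \emph{first line}, with edges $x\to x+1$ of weight $a$, and a \emph{second line}, with edges $x\to x-1$ of weight $b$. From each vertex $x$ a vertical edge leads to the vertex $x$ of the next line. It has weight $1$ if it leaves a first line, and weight $W_k(x)$ if it leaves the second line of step $k$. Vertical edges of weight $1$ enter the lowest line from \emph{sources}, and those leaving the highest line end at \emph{sinks}. The network $\mathcal N'$ is defined in the same way, except that in each step the leftward line comes first and the rightward line second.

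By \eqref{eq:factor}, in either network $Z_n(x)$ is the total weight of the paths from the source $x$ to the sinks. We extend $\mu_{n,x}$ to these paths, with $\gamma_k$ the position at which a path leaves step $k$. Splitting each vertex into an incoming and an outgoing copy turns families of disjoint paths into dimer covers of a planar bipartite graph, although we will not need this.

On a given line, let $\varphi(x)$ be the total weight of the paths from its vertex $x$ to the sinks. Let $\chi(x)$ be the weight of those among them which begin with the vertical edge. Then $\varphi=G_+\chi$ on a rightward line and $\varphi=G_-\chi$ on a leftward line. Let $\psi_k$ be the function $\varphi$ of the first line of step $k+1$, and let $\psi_n\equiv1$. Thus $\psi_0=Z_n$, and $\chi=W_k\psi_k$ on the second line of step $k$.

\begin{lem}\label{lem:ratio}
Let $\kappa=e^{2J+2B}$. On every line, $\varphi(x+1)/\varphi(x)$ and $\chi(x+1)/\chi(x)$ lie in $[\kappa^{-1},\kappa]$.
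\end{lem}
\begin{proof}
Consecutive values of $p_\theta$ have ratio in $[e^{-2J},e^{2J}]$, so by \eqref{eq:factor} the same holds for each $\psi_k$. Hence the claimed bound holds for $W_k\psi_k$. It is preserved by $G_\pm$, which are positive combinations of translations.
\end{proof}

\subsection{Two paths}

Fix $r\ge1$, and let $\gamma,\gamma'$ be independent paths with laws $\mu_{n,0}$ and $\mu_{n,r}$ in the same environment. They \emph{meet} if they share a vertex. Let $\tau$ be the step in which they first meet, with $\tau=\infty$ if they never do. A path occupies an interval on each line, so $\gamma$ stays strictly to the left of $\gamma'$ until they meet.

For a vertex $x$ of a given line, let $\bv(x)\in[0,\infty)^2$ record the total weights of the paths from the sources $0$ and $r$ which arrive at $x$ by the vertical edge. Define $\bs(x)$ in the same way for the horizontal edge, and let $\bu=\bv+\bs$. Then on every line
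\begin{equation}\label{eq:Zvec}
\mathbf Z:=(Z_n(0),Z_n(r))=\sum_x\bv(x)\varphi(x)=\sum_x\bu(x)\chi(x).
\end{equation}
If $v$ is the vertex at position $m$ of the line, set
\[
D_v=\begin{cases}\det(\bs(m),\bv(m))&\text{on a rightward line},\\ \det(\bv(m),\bs(m))&\text{on a leftward line},\end{cases}
\qquad
\pi_v=\frac{D_v\,\varphi(m)^2}{Z_n(0)Z_n(r)} .
\]
Finally, let $K_k(x,y)$ be the part of the sum $Z_k(x)$ with $\gamma_k=y$.

\begin{lem}\label{lem:lgv}
The following hold in either network.
\begin{enumerate}[(i)]
\item $D_v\ge0$, and $\pi_v$ is the probability that the first common vertex of $\gamma$ and $\gamma'$ is $v$.
\item For $x<y$, the determinant $K_k(0,x)K_k(r,y)-K_k(0,y)K_k(r,x)$ is the total weight of disjoint pairs of paths from $0$ and $r$ which leave step $k$ at $x$ and $y$. In particular, it is nonnegative.
\item $\mu_{n,r}(\gamma_k)-\mu_{n,0}(\gamma_k)=\mu_{n,0}\otimes\mu_{n,r}\big((\gamma'_k-\gamma_k)\mathbf 1\{\tau>k\}\big)\ge0$.
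\end{enumerate}
\end{lem}
\begin{proof}
Exchanging two paths after their first common vertex is a weight preserving involution. In the determinants of (i) and (ii), it cancels the pairs which meet before reaching the two terminal edges. The remaining pairs keep their order, and therefore appear with a plus sign. This is the Lindstr\"om--Gessel--Viennot argument. On $\{\tau\le k\}$ the involution changes the sign of $\gamma_k'-\gamma_k$, which gives (iii).
\end{proof}

Let $\mathsf P$ be the law of $(\gamma,\gamma')$ in $\mathcal N$, averaged over $\omega$, and let $q_n(r)=\mathsf P(\tau\le n)=\EE\sum_v\pi_v$.

\begin{lem}\label{lem:meet}
For every $y\in\RR$ we have $\sum_{r\ge1}q_n(r)\le 8\,\EE\,\mu_n(|\gamma_n-y|)$. For fixed $r$, we have $q_n(r)\to1$ as $n\to\infty$.
\end{lem}
\begin{proof}
By the same involution, $q_n(r)\le2\mathsf P(\gamma_n'\le\gamma_n)$. On this event, one of $|\gamma_n-y|$ and $|\gamma_n'-r-y|$ is at least $r/2$, and these two variables have the same law. So $q_n(r)\le4\mathsf P(|\gamma_n-y|\ge r/2)$, and we sum over $r$.

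Next, suppose $\epsilon=1-q_n(r)>0$. The left side of Lemma~\ref{lem:lgv}(iii) has mean $r$ by translation invariance. Markov's inequality then gives
\[
\mathsf P(\tau>k,\ \gamma_k'-\gamma_k\le 2r/\epsilon)\ge\epsilon/2,\qquad 0\le k<n .
\]
Given $\omega$ and the paths up to time $k$, with $\gamma_k=x$, the path $\gamma$ makes at least $j$ moves on the next line with probability $a^j\psi_k(x+j)/\psi_k(x)\ge(a/\kappa)^j$. For $j=\gamma_k'-\gamma_k$ this forces a meeting. Summing over $k$ yields $n\epsilon\,(a/\kappa)^{2r/\epsilon}\le2$, so $\epsilon\to0$.
\end{proof}

\section{Fluctuations of the increments}\label{sec:incr}

\subsection{The translation identity}

We state the identity here and postpone its proof to Section~\ref{sec:transl}.

\begin{prop}\label{prop:identity}
Let $r\ge1$, and consider either network. To each vertex $v$, at position $m$ of its line, one can associate a random, possibly degenerate, triangle $\mathcal T_v$ with
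\begin{equation}\label{eq:tri}
\begin{gathered}
\operatorname{Area}(\mathcal T_v)=\tfrac12D_v\big(\varphi(m+1)-\varphi(m)\big)^2,\\
\mathcal T_v\subset[\kappa^{-1}Z_n(0),\kappa Z_n(0)]\times[\kappa^{-1}Z_n(r),\kappa Z_n(r)],
\end{gathered}
\end{equation}
such that for every $g\in C^2(\RR)$
\begin{equation}\label{eq:identity}
\EE\big[g(\Delta_n(r+1))\big]-\EE\big[g(\Delta_n(r))\big]
=\EE\sum_v\iint_{\mathcal T_v}g''\Big(\log\frac{z_2}{z_1}\Big)\frac{dz_1\,dz_2}{z_1z_2}.
\end{equation}
\end{prop}

Put $\rho_v=\varphi(m+1)/\varphi(m)-1$, so that $|\rho_v|\le\kappa$. By \eqref{eq:tri},
\begin{equation}\label{eq:area}
\tfrac12\kappa^{-2}\pi_v\rho_v^2\le\iint_{\mathcal T_v}\frac{dz_1\,dz_2}{z_1z_2}\le\tfrac12\kappa^{2}\pi_v\rho_v^2,
\end{equation}
and $|\log(z_2/z_1)-\Delta_n(r)|\le2\log\kappa$ on $\mathcal T_v$.

\subsection{Moments of the increments}

Let $V_n(r)=\EE[\Delta_n(r)^2]$.

\begin{prop}\label{prop:V}
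For all $n,r\ge1$, we have $c\,q_n(r)\le V_n(r+1)-V_n(r)\le Cq_n(r)$.
\end{prop}
\begin{proof}
Take $g(x)=x^2$. By \eqref{eq:identity} and \eqref{eq:area}, the difference $V_n(r+1)-V_n(r)$ is comparable to $\EE\sum_v\pi_v\rho_v^2$, in either network. This gives the upper bound.

For the lower bound, we first claim that
\begin{equation}\label{eq:nondeg}
\EE[\pi_v\rho_v^2]\ge c\,\EE[\pi_v]\qquad\text{if $v$ lies on a second line.}
\end{equation}
Let $v$ be at position $m$ in step $k$. If the line is leftward, set $W=W_k(m+1)$. Then
\[
\frac{\varphi(m+1)-\varphi(m)}{\varphi(m)}=tW-(1-b),\qquad t=\frac{\psi_k(m+1)}{\varphi(m)} .
\]
If it is rightward, set $W=W_k(m)$. Then
\[
\frac{\varphi(m)-\varphi(m+1)}{\varphi(m+1)}=tW-(1-a),\qquad t=\frac{\psi_k(m)}{\varphi(m+1)} .
\]
In both cases $t$ does not depend on $W$, and the left side is comparable to $\rho_v$ in absolute value. For all real $s,t$ we have $\EE[(tW-s)^2]\ge s^2\var[W]/\EE[W^2]$. Changing the single weight $W$ changes $\pi_v$ by a bounded factor. Averaging over $W$ first therefore proves \eqref{eq:nondeg}.

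It remains to bound the probability of a first meeting on a first line of $\mathcal N$ by the probabilities of first meetings on second lines of $\mathcal N$ and $\mathcal N'$. Suppose the paths enter step $k$ at $x<y$ without having met. By Lemma~\ref{lem:lgv}(ii), the total weight of such histories is the same in both networks. Let $\chi=W_k\psi_k$, and compare the weights of three continuations.
\begin{itemize}
\item In $\mathcal N$, the paths meet on the first line. This has weight $a^{y-x}(G_+G_-\chi)(y)^2$.
\item In $\mathcal N'$, neither path moves on the first line, and the left path reaches $y$ on the second. This has weight $a^{y-x}(G_+\chi)(y)^2$.
\item In $\mathcal N$, the paths leave the first line at $y-1$ and $y$, and the right path then steps to the left. This has weight $a^{y-x-1}b\,(G_-\chi)(y-1)^2$.
\end{itemize}
The last two are first meetings on a second line. By \eqref{eq:factor}, the first weight is at most $C$ times the sum of the other two. We sum over $x,y,k$ and apply \eqref{eq:nondeg} in both networks to obtain the lower bound.
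\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:incr}]
By Lemma~\ref{lem:ratio}, $|\Delta_n(1)|\le\log\kappa$. Summing Proposition~\ref{prop:V} gives
\begin{equation}\label{eq:Vsum}
c\sum_{1\le s<r}q_n(s)\le V_n(r)\le C+C\sum_{1\le s<r}q_n(s).
\end{equation}
Both claims about the second moment follow from Lemma~\ref{lem:meet} and $q_n\le1$. Since $\sum_v\pi_v\le1$ for every $\omega$, the choice $g(x)=x^4$ in \eqref{eq:identity} gives
\[
\EE[\Delta_n(r+1)^4]-\EE[\Delta_n(r)^4]\le C\big(1+V_n(r)\big)\le Cr .
\]
Summing over $r$ bounds the fourth moment.
\end{proof}

We record two consequences for later use.

\begin{cor}\label{cor:var}
For every $y\in\RR$, we have $\var[h_n]\le C+C\,\EE\,\mu_n(|\gamma_n-y|)$.
\end{cor}
\begin{proof}
The variables $h_n(r)$ are translates of a bounded function of an i.i.d.\ field. By mixing, $V_n(r)\to2\var[h_n]$ as $r\to\infty$. Now use \eqref{eq:Vsum} and Lemma~\ref{lem:meet}.
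\end{proof}

\begin{cor}\label{cor:max}
For $0<\delta\le1$, we have $\EE\sup_{x\in\ZZ}\big(|\Delta_n(x)|-\delta|x|\big)\le C/\delta$.
\end{cor}
\begin{proof}
Dyadic chaining and the fourth moment bound give
\[
\Big\|\max_{|x|\le2^j}|\Delta_n(x)|\Big\|_4\le C\sum_{i=0}^j(2^{j-i}4^i)^{1/4}\le C2^{j/2}.
\]
So $X_j=\max_{|x|\le2^j\delta^{-2}}|\Delta_n(x)|$ satisfies $\EE[X_j^4]\le C4^j\delta^{-4}$. The supremum is at most $X_0+\sum_{j\ge1}(X_j-2^{j-1}/\delta)_+$. Since $(X-t)_+\le X^4/t^3$, the $j$th term has mean at most $C2^{-j}/\delta$.
\end{proof}

\section{Fluctuation exponents and the limit shape}\label{sec:fluct}

Write $f_n(\theta)=\EE[h_n^\theta]$ and $\sigma_n(\theta)^2=\var[h_n^\theta]$. Fix $\delta_0\in(0,1]$ such that $I'=I+[-\delta_0,\delta_0]$ lies in $(-J,J)$. We use the results of Section~\ref{sec:incr} on $I'$.

\subsection{The upper bound}\label{subsec:upper}

Let $h'_m$ be the free energy of length $m$ built from the rows $n+1,\dots,n+m$. It is independent of $\mu_n$, and for any $y\in\ZZ$
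\begin{equation}\label{eq:concat}
f_{n+m}-f_n-f_m=\EE\log\mu_n\big(e^{h_m'(\gamma_n)-h_m'(y)}\big).
\end{equation}
The right side is nonnegative by Jensen's inequality. Hence $\Lambda=\lim f_n/n=\sup f_n/n$ exists, and
\[
e_n(\theta):=n\Lambda(\theta)-f_n(\theta)\ge0 .
\]
Each $h_n^\theta$ is convex in $\theta$, so $\Lambda$ is convex. Let $\mm_n=n\Lambda''$, understood as a measure on $(-J,J)$.

\begin{prop}\label{prop:upper}
Let $\theta\in I$, and let $v$ be a subgradient of $\Lambda$ at $\theta$. Suppose that $0<d\le\delta_0$ and $\mm_n((\theta-d,\theta+d))\le d^{-2}$. Then
\[
\sigma_n(\theta)+e_n(\theta)\le C/d,\qquad \sup_{N\ge n}\EE\,\mu_N^\theta(|\gamma_n-nv|)\le C/d^{2}.
\]
\end{prop}
\begin{proof}
We drop the subscript $n$ from $f,\sigma,e,\mm$. All tilts below lie in $(\theta-d,\theta+d)$. For a tilt $t$, an integer $y$ and $\delta>0$, let
\[
\Psi(t,\delta,y)=\EE\log\mu_n^t\big(e^{\delta|\gamma_n-y|}\big).
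\]
We have $\mu_n^t(e^{\pm\delta\gamma_n})=Z_n^{t\pm\delta}/Z_n^t$ and $e^{|x|}\le e^x+e^{-x}$. Therefore
\begin{equation}\label{eq:Psi}
\Psi(t,\delta,y)\le\log2+\max_\pm\big[f(t\pm\delta)-f(t)\mp\delta y\big]+\sigma(t+\delta)+\sigma(t-\delta).
\end{equation}

\paragraph{The nonrandom error.} By Corollary~\ref{cor:max}, the right side of \eqref{eq:concat} is at most $C/\delta+\Psi(t,\delta,y)$, uniformly in $m$. Average over $m=0,n,\dots,(j-1)n$ and let $j\to\infty$. This gives
\[
e(t)\le C/\delta+\Psi(t,\delta,y).
\]
Choose $y$ within distance $1$ of the real number which makes the two brackets in \eqref{eq:Psi} equal. Their maximum is then at most
\[
\delta+\frac{f(t+\delta)+f(t-\delta)}2-f(t)
\le\delta+\frac\delta2\,\mm([t-\delta,t+\delta])+e(t)-\frac{e(t+\delta)+e(t-\delta)}2 .
\]
The term $e(t)$ cancels, and we are left with
\begin{equation}\label{eq:e}
e(t+\delta)+e(t-\delta)\le C/\delta+\delta\,\mm([t-\delta,t+\delta])+2\sigma(t+\delta)+2\sigma(t-\delta).
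\end{equation}
Since $e\ge0$, applying \eqref{eq:e} at $t+\delta$ bounds $e(t)$.

Now let $y_t$ be the integer part of $n$ times a subgradient of $\Lambda$ at $t$, with $y_\theta=\lfloor nv\rfloor$. For $y=y_t$, each bracket in \eqref{eq:Psi} is at most $e(t)+\delta\,\mm([t-\delta,t+\delta])+\delta$. Altogether,
\begin{equation}\label{eq:star}
e(t)+\Psi(t,\delta,y_t)\le C\Big(\delta^{-1}+\delta d^{-2}+\sup_{|t'-t|\le2\delta}\sigma(t')\Big).
\end{equation}

\paragraph{Closing the inequality.} Let
\[
X=\sup_{|t-\theta|<d}\,(d-|t-\theta|)\,\sigma(t),
\]
which is finite because $\sigma\le Bn$. Given $t$, put $s=d-|t-\theta|$ and $\delta=s/4$. The supremum in \eqref{eq:star} is then at most $2X/s$. By Corollary~\ref{cor:var} and Jensen's inequality,
\[
\sigma(t)^2\le C+C\,\Psi(t,\delta,y_t)/\delta\le C(1+X)/s^2 .
\]
Thus $X^2\le C(1+X)$, and $X\le C$. Using \eqref{eq:star} once more, we conclude that
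\[
\sigma(\theta)+e(\theta)+\Psi(\theta,d/4,y_\theta)\le C/d .
\]

\paragraph{Longer polymers.} Let $\delta=d/8$ and $y=y_\theta$, and set $M=\sup_x(|h'_{N-n}(x)-h'_{N-n}(y)|-\delta|x-y|)$. The law of $\gamma_n$ under $\mu_N$ is its law under $\mu_n$ reweighted by $e^{h'_{N-n}(\gamma_n)-h'_{N-n}(y)}$. Bounding the normalizing constant from below by Jensen's inequality, we get
\[
\delta\,\mu_N(|\gamma_n-y|)\le\log\mu_N\big(e^{\delta|\gamma_n-y|}\big)
\le2M+\log\mu_n\big(e^{2\delta|\gamma_n-y|}\big)+\delta\,\mu_n(|\gamma_n-y|).
\]
By Corollary~\ref{cor:max} and the bound on $\Psi$, the right side has mean at most $C/d$.
\end{proof}

We do not yet know that $\Lambda$ is differentiable, so for now we define
\begin{equation}\label{eq:dsup}
d_n(t)=\sup\big\{\delta\in(0,J-|t|):\ \delta^2\,\mm_n([t-\delta,t+\delta])\le1\big\}.
\end{equation}
This agrees with \eqref{eq:dn} once Theorem~\ref{thm:shape} is proved. For fixed $n$, the function $d_n$ is bounded away from zero on compact sets. The next lemma is the argument of \cite{WA90,NP95}.

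\begin{lem}\label{lem:quarter}
For $\theta\in I$ and $n\ge n_0$, we have $d_n(\theta)\le Cn^{-1/4}$. In particular, Proposition~\ref{prop:upper} applies with $d=d_n(\theta)$.
\end{lem}
\begin{proof}
For a site $z=(x,k)$, let $\nu_z=\EE\,\mu_n(\gamma_k=x)$. We have $\partial h_n/\partial\omega(z)=\mu_n(\gamma_k=x)$, and this changes by a factor of at most $e^{2B}$ as $\omega(z)$ varies in $[-B,B]$. So $\EE[h_n\mid\omega(z)]$ has slope at least $e^{-2B}\nu_z$. By orthogonality,
\[
\sigma_n(\theta)^2\ge\sum_z\var\big[\EE[h_n\mid\omega(z)]\big]\ge c\sum_z\nu_z^2 .
\]
Let $d=\min(d_n(\theta),\delta_0)$. Proposition~\ref{prop:upper} applies with this $d$ at every length $k\le n$. Hence $\nu_{(\cdot,k)}$ puts mass at least $1/2$ on a set of at most $Cd^{-2}$ sites, and $\sum_x\nu_{(x,k)}^2\ge cd^2$. It follows that $cnd^2\le C/d^2$, that is, $d\le Cn^{-1/4}$. For large $n$ this forces $d=d_n(\theta)$.
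\end{proof}

\subsection{The lower bound}

We need two tilts close to $\theta$ whose polymers are far apart compared to their own fluctuations. If $0<\Lambda''(\theta)<\infty$, then $\theta\pm An^{-1/3}$ will do for large $A$. The following lemma handles an arbitrary convex function.

\begin{lem}\label{lem:tilts}
For each $M\ge1$ there is $A=A(M)$ with the following property. For all large $n$, uniformly in $\theta\in I$, there are tilts $\theta_\pm$ such that $2d_n(\theta)\le\pm(\theta_\pm-\theta)\le Ad_n(\theta)$ and
\[
\mm_n([\theta_-,\theta_+])\ge M\max_\pm d_n(\theta_\pm)^{-2}.
\]
\end{lem}
\begin{proof}
Let $d=d_n(\theta)$, $L=\lceil16M\rceil$ and $A=2+20L\sqrt M$. By Lemma~\ref{lem:quarter}, all intervals below lie in $I'$ for large $n$. By \eqref{eq:dsup},
\begin{equation}\label{eq:mass}
\mm_n([t-\delta,t+\delta])>\delta^{-2}\qquad\text{whenever }\delta>d_n(t).
\end{equation}
We find $\theta_+$ with $\mm_n([\theta-2d,\theta_+])\ge Md_n(\theta_+)^{-2}$. The construction of $\theta_-$ is symmetric.

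If some $t\in[\theta+2d,\theta+Ad]$ has $d_n(t)\ge2\sqrt M\,d$, take $\theta_+=t$ and use \eqref{eq:mass} at $\theta$ with $\delta=2d$. Otherwise, on this interval the function $S(t)=\sup\{d_n(t'):t\le t'\le\theta+Ad\}$ is at most $2\sqrt M\,d$. Put $t_0=\theta+2d$ and $t_{i+1}=t_i+5LS(t_i)$, and stop at the first $i$ with $S(t_{i+1})>S(t_i)/2$. Until then $S$ is at least halved at each step, so all these points are at most $t_0+10LS(t_0)\le\theta+Ad$. The procedure stops because $d_n$ is bounded away from zero.

Choose $\theta_+\in[t_{i+1},\theta+Ad]$ with $d_n(\theta_+)>S(t_i)/2$. The interval $[t_i,t_{i+1}]$ contains $L$ disjoint closed intervals of radius $2S(t_i)$. By \eqref{eq:mass} each has mass more than $(4d_n(\theta_+))^{-2}$, and the claim follows.
\end{proof}

\begin{prop}\label{prop:lower}
For $\theta\in I$ and $n\ge n_0$, we have $\sigma_n(\theta)\ge c/d_n(\theta)$.
\end{prop}
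\begin{proof}
By Theorem~\ref{thm:incr}, H\"older's inequality and the Paley--Zygmund inequality, there is $c_1>0$ such that
\begin{equation}\label{eq:PZ}
\PP\big(\Delta_N^t(r)\ge c_1\sqrt r\big)\ge c_1
\end{equation}
for all $t\in I'$ and $r\ge2$, once $N$ is large enough. Here we used that $\Delta^t_N(r)$ has mean zero.

Let $d=d_n(\theta)$. Take $\theta_\pm$ from Lemma~\ref{lem:tilts}, and set $r=\lfloor\epsilon d^{-2}\rfloor$. We will choose $M$ large and then $\epsilon\le1/8$ small. By Lemma~\ref{lem:quarter}, $r\to\infty$ with $n$. Fix $N\ge n$ such that \eqref{eq:PZ} holds for $t=\theta_-$.

\paragraph{Separating two polymers.} Let $v_-$ be the left derivative of $\Lambda$ at $\theta_-$, and let $v_+$ be the right derivative at $\theta_+$. Then $L:=n(v_+-v_-)=\mm_n([\theta_-,\theta_+])$, and $L\ge(2d)^{-2}\ge2r$ by \eqref{eq:mass}.

Given $\omega$, let $Y_-$ and $Y_+$ be the positions at time $n$ of independent paths with laws $\mu_{N,r}^{\theta_-}$ and $\mu_{n,0}^{\theta_+}$. Let $\mathsf p$ be the conditional probability that $Y_-\le Y_+$. If $Y_->Y_+$, then one of $|Y_--r-nv_-|$ and $|Y_+-nv_+|$ is at least $L/4$. Apply Proposition~\ref{prop:upper} and Lemma~\ref{lem:quarter} at $\theta_\pm$, with $I'$ in place of $I$. This gives $\EE[1-\mathsf p]\le C/M$. We fix $M$ so that $\PP(\mathsf p<1/2)\le c_1/2$.

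\paragraph{Comparing their increments.} Let $K$ be the kernel $K_n$ at tilt $0$. Put
\[
\phi_-(y)=e^{\theta_-y+h'_{N-n}(y)},\qquad \phi_+(y)=e^{\theta_+y},
\]
where $h'$ is taken at tilt $\theta_-$. Then $K\phi_-(x)=e^{\theta_-x}Z_N^{\theta_-}(x)$ and $K\phi_+(x)=e^{\theta_+x}Z_n^{\theta_+}(x)$. By Lemma~\ref{lem:lgv}(ii),
\[
\mathsf p=\sum_{y\le y'}\frac{K(r,y)\phi_-(y)\,K(0,y')\phi_+(y')}{K\phi_-(r)\,K\phi_+(0)}
\le\frac{K\phi_-(0)\,K\phi_+(r)}{K\phi_-(r)\,K\phi_+(0)} .
\]
In other words,
\begin{equation}\label{eq:sandwich}
\Delta_n^{\theta_+}(r)+\theta_+r\ge\Delta_N^{\theta_-}(r)+\theta_-r+\log\mathsf p .
\end{equation}

\paragraph{Returning to the tilt $\theta$.} The derivative of $\Delta_n^t(r)+tr$ in $t$ is $\mu^t_{n,r}(\gamma_n)-\mu^t_{n,0}(\gamma_n)$, which is nonnegative by Lemma~\ref{lem:lgv}(iii). So
\[
U=\Delta_n^{\theta_+}(r)-\Delta_n^\theta(r)+(\theta_+-\theta)r
\]
is nonnegative, and its mean is at most $Adr$. By \eqref{eq:PZ} and \eqref{eq:sandwich}, with probability at least $c_1/2$ we have
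\[
\Delta_n^\theta(r)+U\ge c_1\sqrt r-Adr-\log2 .
\]
Consequently,
\[
2\sigma_n(\theta)\ge\EE\big[\Delta_n^\theta(r)_+\big]\ge\frac{c_1}2\big(c_1\sqrt r-Adr-\log2\big)-Adr .
\]
Since $dr\le\sqrt{\epsilon r}$, the right side is at least $c/d$ when $\epsilon$ is a small constant and $n$ is large.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:shape} and~\ref{thm:main}]
By Proposition~\ref{prop:upper}, Lemma~\ref{lem:quarter} and Proposition~\ref{prop:lower}, the variance $\sigma_n(\theta)^2$ is comparable to $d_n(\theta)^{-2}$. Together with Lemma~\ref{lem:bks} of the appendix, this gives
\begin{equation}\label{eq:range}
c\,n^{1/2}\le d_n(\theta)^{-2}\le Cn/\log n .
\end{equation}
If $\Lambda$ were affine near $\theta$, then $d_n(\theta)$ would not tend to $0$. If $\Lambda'$ had a jump of size $j>0$ at $\theta$, then $d_n(\theta)^{-2}\ge jn$. Both contradict \eqref{eq:range}. So $\Lambda$ is strictly convex and differentiable, and hence $C^1$. Moreover, $\Lambda(\theta)\ge\log\sum_xp_\theta(x)-B$ tends to infinity as $\theta\to\pm J$, so $\Lambda'$ is onto. This proves Theorem~\ref{thm:shape}.

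The remaining upper bounds in Theorem~\ref{thm:main} are in Proposition~\ref{prop:upper}. The lower bound for the endpoint follows from the one for the variance, by Corollary~\ref{cor:var} and \eqref{eq:range}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kpz}]
By \eqref{eq:dn}, $\ell_n(\theta)=(nQ_n)^{2/3}$, where $Q_n=(\Lambda'(\theta+d_n)-\Lambda'(\theta-d_n))/d_n$ and $d_n\to0$. If $\Lambda''(\theta)$ exists, then $Q_n\to2\Lambda''(\theta)$. This gives (iii). It also gives (i), because a monotone function has a finite derivative almost everywhere. The same fact for the inverse of $\Lambda'$ shows that $\liminf Q_n>0$ for almost every velocity, which gives (ii).
\end{proof}

\section{Translation arguments}\label{sec:transl}

We now prove Proposition~\ref{prop:identity}. Fix $n,r,\theta,g$ and one of the two networks. On $(0,\infty)^2$ consider the one form
\[
\alpha=g'\Big(\log\frac{z_2}{z_1}\Big)\frac{dz_2}{z_2},\qquad
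d\alpha=-g''\Big(\log\frac{z_2}{z_1}\Big)\frac{dz_1\wedge dz_2}{z_1z_2},
\]
and write $[\mathbf y,\bz]$ for its integral along the segment from $\mathbf y$ to $\bz$. For a summable $\mathbf f:\ZZ\to[0,\infty)^2$ and a bounded positive function $\phi$, define
\[
\bz_m(\mathbf f,\phi)=\sum_{x<m}\mathbf f(x)\phi(x)+\sum_{x\ge m}\mathbf f(x)\phi(x+1),\qquad
\cI(\mathbf f,\phi)=\sum_{m\in\ZZ}[\bz_{m+1},\bz_m].
\]
Thus $\bz_m$ is the pair of partition functions obtained by gluing the past $\mathbf f$ to the future $\phi$ with a dislocation at $m$.

We apply this to the pairs $(\bv,\varphi)$ and $(\bu,\chi)$ of each line. By \eqref{eq:Zvec} and Lemma~\ref{lem:ratio}, all the points $\bz_m$ then lie in the rectangle in \eqref{eq:tri}. Since the weights are bounded, this rectangle lies in a deterministic compact subset of $(0,\infty)^2$, and $\bu$ is dominated by a deterministic summable sequence. So all sums below converge absolutely and commute with expectations.

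\subsection{Crossing a row of weights}

This is the only step in which the law of the weights is used.

\begin{lem}\label{lem:row}
Let $\bu$ belong to the second line of step $k$. Then $\EE\,\cI(\bu,W_k\psi_k)=\EE\,\cI(W_k\bu,\psi_k)$.
\end{lem}
\begin{proof}
Write $W=W_k$ and $\psi=\psi_k$. The function $\bu$ depends only on earlier rows, and $\psi$ only on later rows. Condition on all of these rows, and fix $m$. Let
\begin{align*}
\bR&=\sum_{x<m}\bu(x)W(x)\psi(x)+\sum_{x>m}\bu(x)W(x+1)\psi(x+1),\\
\bR'&=\sum_{x<m}\bu(x)W(x)\psi(x)+\sum_{x>m}\bu(x)W(x)\psi(x+1),
\end{align*}
and let $\Phi(\bR,t)=[\bR+\psi(m)\bu(m),\ \bR+t\bu(m)]$. In both polygons, the $m$th side is parallel to $\bu(m)$. The $m$th term of $\cI(\bu,W\psi)$ is therefore
\[
\Phi\big(\bR,W(m+1)\psi(m+1)\big)-\Phi\big(\bR,W(m)\psi(m)\big),
\]
while the $m$th term of $\cI(W\bu,\psi)$ is
\[
\Phi\big(\bR',W(m)\psi(m+1)\big)-\Phi\big(\bR',W(m)\psi(m)\big).
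\]
The vectors $\bR$ and $\bR'$ have the same law. The first involves neither $W(m)$ nor $W(m+1)$, and the second does not involve $W(m)$. So the three pairs $(\bR,W(m+1))$, $(\bR,W(m))$ and $(\bR',W(m))$ have the same law, and the two terms have the same mean.
\end{proof}

\subsection{Crossing a geometric step}

This step is deterministic.

\begin{lem}\label{lem:line}
On each line there are triangles $\mathcal T_v$, indexed by its vertices and satisfying \eqref{eq:tri}, such that
\[
\cI(\bv,\varphi)-\cI(\bu,\chi)=\sum_v\iint_{\mathcal T_v}g''\Big(\log\frac{z_2}{z_1}\Big)\frac{dz_1\,dz_2}{z_1z_2}.
\]
\end{lem}
\begin{proof}
Write $\nabla\phi(x)=\phi(x+1)-\phi(x)$. By \eqref{eq:Zvec}, the two polygons have vertices
\[
\bz_m=\mathbf Z+\sum_{x\ge m}\bv(x)\nabla\varphi(x),\qquad
\bz'_m=\mathbf Z+\sum_{x\ge m}\bu(x)\nabla\chi(x).
\]
Let $\mathcal Q_m$ be the closed contour $\bz_{m+1}\to\bz_m\to\bz_m'\to\bz_{m+1}'\to\bz_{m+1}$, and let $v$ be the vertex at position $m$. Note that $\bz_m'-\bz_{m+1}'$ is a multiple of $\bu(m)$.

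\paragraph{Rightward line.} Here $\chi(x)=\varphi(x)-a\varphi(x+1)$ and $\bs(x+1)=a\bu(x)$. Hence
\[
\bu(x)\nabla\chi(x)=\bu(x)\nabla\varphi(x)-\bs(x+1)\nabla\varphi(x+1).
\]
Summing over $x\ge m$ gives
\[
\bz_m'=\bz_m+\bs(m)\nabla\varphi(m)=\bz_{m+1}+\bu(m)\nabla\varphi(m).
\]
So $\bz_m',\bz_{m+1}',\bz_{m+1}$ are collinear, and $\mathcal Q_m$ reduces to the triangle $\bz_{m+1}\to\bz_m\to\bz_m'\to\bz_{m+1}$. Its signed area is
\[
\tfrac12\det(\bv(m),\bs(m))\,(\nabla\varphi(m))^2=-\tfrac12D_v(\nabla\varphi(m))^2 .
\]

\paragraph{Leftward line.} Here $\chi(x)=\varphi(x)-b\varphi(x-1)$ and $\bs(x-1)=b\bu(x)$. Summing in the same way over $x\ge m+1$ gives
\[
\bz_{m+1}'=\bz_{m+1}-\bs(m)\nabla\varphi(m)=\bz_m-\bu(m)\nabla\varphi(m).
\]
So $\bz_m,\bz_m',\bz_{m+1}'$ are collinear, and $\mathcal Q_m$ reduces to the triangle $\bz_{m+1}\to\bz_m\to\bz_{m+1}'\to\bz_{m+1}$. Its signed area is
\[
-\tfrac12\det(\bv(m),\bs(m))\,(\nabla\varphi(m))^2=-\tfrac12D_v(\nabla\varphi(m))^2 .
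\]

In both cases we call the triangle $\mathcal T_v$. Its corners lie in the rectangle in \eqref{eq:tri}, so all of it does. Since $D_v\ge0$, it is traversed clockwise, and Green's theorem gives
\[
\oint_{\mathcal Q_m}\alpha=\iint_{\mathcal T_v}g''\Big(\log\frac{z_2}{z_1}\Big)\frac{dz_1\,dz_2}{z_1z_2}.
\]
Now sum over $m$. The terms $[\bz_m,\bz_m']$ telescope, and they tend to $0$ as $m\to\pm\infty$ because $\bs(m)\to0$. What remains is $\cI(\bv,\varphi)-\cI(\bu,\chi)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:identity}]
On the lowest line, $\varphi=Z_n$ and $\bv(x)=(\mathbf 1\{x=0\},\mathbf 1\{x=r\})$. Only the sides $m=r$ and $m=0$ of the polygon can be nontrivial. Along the first, $z_1=Z_n(0)$ is fixed and $z_2$ moves from $Z_n(r)$ to $Z_n(r+1)$. Along the second, $z_2$ is fixed, so $\alpha$ vanishes. Thus, on the lowest line,
\[
\cI(\bv,\varphi)=g(\Delta_n(r+1))-g(\Delta_n(r)).
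\]

Within a step, the pair $(\bu,\chi)$ of the first line is the pair $(\bv,\varphi)$ of the second. The pair $(\bu,\chi)$ of the second line of step $k$ is $(\bu,W_k\psi_k)$, and the pair $(\bv,\varphi)$ of the next line is $(W_k\bu,\psi_k)$. By Lemma~\ref{lem:row}, these two give the same value of $\EE\,\cI$. After the last step $\psi_n\equiv1$, so the polygon is a single point and $\cI=0$. Taking expectations in Lemma~\ref{lem:line} and summing over the $2n$ lines gives \eqref{eq:identity}.
\end{proof}

\appendix
\section{A sublinear variance bound}\label{app:bks}

The following is the argument of Benjamini, Kalai and Schramm \cite{BKS03}. It uses Talagrand's inequality \cite{Tal94}: if $f$ is a function of finitely many independent fair bits, and $\nabla_if$ is its change when bit $i$ is flipped, then
\begin{equation}\label{eq:tal}
\var[f]\le C\sum_i\frac{\|\nabla_if\|_2^2}{1+\log(\|\nabla_if\|_2/\|\nabla_if\|_1)}
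\end{equation}
with a universal constant $C$.

\begin{lem}\label{lem:bks}
For $\theta\in I$ and $n\ge n_0$, we have $\var[h_n]\le Cn/\log n$.
\end{lem}
\begin{proof}
Let $m=\lceil\sqrt n\,\rceil$ and $\bar h=\frac1m\sum_{x=0}^{m-1}h_n(x)$. By Theorem~\ref{thm:incr}, $\|h_n-\bar h\|_2^2\le Cm$, so it suffices to bound $\var[\bar h]$. By translation invariance, the numbers $\bar\nu_z=\EE[\partial\bar h/\partial\omega(z)]$ satisfy $\bar\nu_z\le1/m$ and $\sum_z\bar\nu_z=n$.

Write each $\omega(z)$ as a nondecreasing function of a uniform variable, and expand that variable in binary digits. Flipping digit $j$ changes $\omega(z)$ by at most $2B$. By monotonicity, the mean absolute change is at most $4B2^{-j}$. The derivative $\partial\bar h/\partial\omega(z)$ lies in $[0,1]$, and it varies by a bounded factor with $\omega(z)$. Hence, for $i=(z,j)$,
\[
s_i:=\|\nabla_i\bar h\|_1\le C\bar\nu_z2^{-j}\le C/m,\qquad \|\nabla_i\bar h\|_2^2\le2Bs_i .
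\]
The same bounds hold for conditional expectations of $\bar h$ given finitely many bits. By martingale convergence we may therefore assume that there are finitely many bits.

If $\|\nabla_i\bar h\|_2^2\le s_im^{-1/2}$, the $i$th term of \eqref{eq:tal} is at most $s_im^{-1/2}$. Otherwise $\|\nabla_i\bar h\|_2^2/s_i^2\ge c\,m^{1/2}$, and the term is at most $Cs_i/\log m$. Since $\sum_is_i\le Cn$, the lemma follows.
\end{proof}

\end{document}
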